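\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\A{{\mathcal A}}
\def\UU{\overline{\mathcal A}}
\def\U{{\mathcal U}}
\def\T{{\mathcal T}}
\def\D{{\mathcal D}}
\def\M{{\mathcal M}}
\def\O{{\mathcal O}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\kk{{\Bbbk}}
\def\Rep{\operatorname{Rep}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title{Krylov Minors and Generalized Cluster Structures on Coulomb Branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantized $K$-theoretic Coulomb branches are expected to carry cluster structures, and this is known for quiver gauge theories without loops. We prove that for any product $G$ of general linear groups and any representation $N$ of $G$, the Coulomb branch algebra is the ring of universally Laurent elements of an explicit quantum generalized cluster structure. The exchange polynomials that account for $N$ are characteristic polynomials evaluated at products of ratios of Krylov minors. In particular, we obtain cluster structures for all quivers with loops and on the spherical double affine Hecke algebra of $GL_n$ for every $n$.
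\end{abstract}
\maketitle

\section{Introduction}

Among the rings that are expected to be governed by the cluster combinatorics of \cite{FZ} are the algebras of line operators in four-dimensional $\mathcal N=2$ gauge theories \cite{GMN}. For a gauge group $G$ and a matter representation $N$, such an algebra has a mathematical definition: it is the quantized $K$-theoretic Coulomb branch $\A(G,N)$ of Braverman, Finkelberg and Nakajima \cite{BFN}. The conjecture that $\A(G,N)$ carries a cluster structure is usually attributed to Gaiotto; see \cite{SS,CW2} for its mathematical versions and \cite{AG} for a recent physical treatment. Cautis and Williams \cite{CW1} proved it for $G=GL_n$ and $N=0$, and Schrader and Shapiro \cite{SS} established it for quiver gauge theories without loops.

A single loop already leads to a classical object, the spherical double affine Hecke algebra of $GL_n$. For $n=2$ it was embedded into a quantum cluster Poisson algebra in \cite{DKSS}. To our knowledge, no cluster description has been proved for this algebra when $n\ge3$, nor for general representations $N$ that do not come from quivers.

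In this paper, we settle the problem for every product $G$ of general linear groups and every $N$. We show that $\A(G,N)$ coincides with the ring of universally Laurent elements of an explicit seed (Theorem~\ref{main}). The equality holds over $\Z[q^{\pm1/2}]$ and equivariantly with respect to a flavor group that need not be abelian. The seed is obtained from the seed of the pure gauge theory by adding one vertex for each nonzero antidominant weight $\nu$ of $N$. This vertex has multiplicity $\dim N_\nu$, so in general the structure is a generalized one in the sense of \cite{CS,GSV1}. For quiver theories with abelian flavor group it can be replaced by an ordinary one.

Exchange polynomials of a similar form appear in the work of Gekhtman, Shapiro and Vainshtein on periodic staircase matrices \cite[Theorem 3.2 and Proposition 3.6]{GSV2}. On the divisor where a Krylov determinant vanishes, an eigenvalue becomes a ratio of two minors. The characteristic polynomial evaluated at this ratio therefore vanishes on the divisor, and this produces a generalized exchange relation. In our setting, ratios of minors arise along divisors at infinity. The cluster variables of the pure theory are quantum Krylov minors. Along the divisor associated with $\nu$, the monomial $x^\nu$ in the eigenvalues becomes a product of ratios of such minors, see \eqref{ratio}. Consequently, the divisibility condition that $N_\nu$ imposes in terms of eigenvalues turns into the Laurent condition for one generalized mutation.

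Several ingredients are borrowed. The description of a mutation as a blow-up on a toric boundary is due to Gross, Hacking and Keel \cite{GHK}. Proposition~\ref{bound} is a variant of \cite[Theorem 5.1]{BZ}. The passage from the pure theory to a theory with matter by regularity conditions is close to Teleman's construction \cite{Te}, and the rule of attaching a vertex to a lowest weight appears in \cite{ACC}. The pure case (Lemma~\ref{pure}) is essentially known \cite{CW1,SS}; we prove it in the form we need, starting from the operators of Di Francesco and Kedem \cite{DK1,DK2}. We do not treat gauge groups of other types, and we do not claim that $\A(G,N)$ is generated by cluster variables.

The paper is organized as follows. Section~\ref{gcs} fixes our conventions on quantum generalized cluster structures. Section~\ref{construct} contains the construction of the seed and the main theorem. Three applications follow: quivers with loops and the double affine Hecke algebra (Section~\ref{loops}), a nonabelian flavor group (Section~\ref{flavor}), and the symmetric square (Section~\ref{sym}). Proofs of the auxiliary statements are collected in Section~\ref{proofs}.

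\section{Generalized cluster structures}\label{gcs}

We use cluster structures of Poisson type \cite{FG}, with exchange polynomials of higher degree as in \cite{Na}. Let $\kk$ be a commutative Noetherian domain with a distinguished invertible element $v$, and put $q=v^2$. Let $L$ be a lattice with a nondegenerate skew-symmetric integer form $(\cdot,\cdot)$. The \emph{quantum torus} $\T$ has a $\kk$-basis $X^\gamma$, $\gamma\in L$, with
\[
X^\gamma X^\delta=v^{(\gamma,\delta)}X^{\gamma+\delta}.
\]
Its skew field of fractions is denoted $\F$.

A \emph{string} is a polynomial $P(y)=1+p_1y+\dots+p_dy^d\in\kk[y]$ with $d\ge1$ and $p_d$ invertible. For $m\ge0$ put
\[
P^{[m]}(y)=\prod_{s=1}^mP(v^{1-2s}y),\qquad P^{[-m]}(y)=\prod_{s=1}^mP(v^{2s-1}y)^{-1}.
\]
Then for all integers $m$, $m'$,
\begin{equation}\label{cocycle}
P^{[m+m']}(y)=P^{[m]}(y)P^{[m']}(q^{-m}y).
\end{equation}

A \emph{seed} $\Sigma$ consists of a quantum torus in $\F$ with its basis $\{X^\gamma\}$, and a finite set of vertices $i$, each equipped with a nonzero vector $\gamma_i\in L$ and a string $P_i$. The degree $d_i$ of $P_i$ is the \emph{multiplicity} of $i$, and $i$ is \emph{special} if $d_i>1$. The quiver of $\Sigma$ has $(\gamma_i,\gamma_j)$ edges $i\to j$ whenever this number is positive.

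By \eqref{cocycle}, each vertex $k$ defines an automorphism of $\F$,
\[
\theta_k(X^\gamma)=P_k^{[(\gamma_k,\gamma)]}(X^{\gamma_k})X^\gamma .
\]
Let $p$ be the leading coefficient of $P_k$, and let $b_j=\max(0,(\gamma_j,\gamma_k))$. The \emph{adjacent seed} in direction $k$ has the torus $\theta_k(\T)$ with the basis $\{\theta_k(X^\gamma)\}$, and
\begin{equation}\label{mutation}
\begin{aligned}
\gamma_k'&=-\gamma_k, & P_k'(y)&=p^{-1}y^{d_k}P_k(y^{-1}),\\
\gamma_j'&=\gamma_j+d_kb_j\gamma_k,\quad & P_j'(y)&=P_j(p^{b_j}y)\qquad(j\ne k).
\end{aligned}
\end{equation}
If all strings are linear, $P_i=1+z_iy$, then this is the usual quantum mutation of the cluster Poisson variables $z_iX^{\gamma_i}$. The ring of \emph{universally Laurent elements} $\UU(\Sigma)$ is the intersection of the tori of all seeds obtained from $\Sigma$ by sequences of mutations.

Let $\rho\subset L\otimes\mathbb R$ be an open ray that contains some of the vectors $\gamma_i$. There is a surjection $\deg_\rho\colon L\to\Z$ such that $(\gamma_i,\cdot)=e_i\deg_\rho$ with $e_i>0$ for all $\gamma_i\in\rho$. It defines a grading of $\T$. Put
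\[
H_{\rho,m}=\prod_{\gamma_i\in\rho}P_i^{[me_i]}(X^{\gamma_i}).
\]
Let $\T_\rho$ be the set of $f\in\T$ whose component of degree $m$ lies in $H_{\rho,m}\T$ for every $m>0$. The \emph{upper bound} $\U(\Sigma)$ is the intersection of $\T$ with all $\T_\rho$.

\begin{proposition}\label{bound}
For any seed, $\UU(\Sigma)=\U(\Sigma)$.
\end{proposition}

We need this statement without any assumption of full rank or coprimality, so a proof is given in Section~\ref{boundproof}.

\section{The seed of a Coulomb branch}\label{construct}

Let $G$ and $F$ be products of general linear groups, where the \emph{flavor group} $F$ may be trivial. Let $N$ be a finite-dimensional representation of $G\times F$. From now on $\kk=\Rep(F)[v^{\pm1}]$, with $v$ an indeterminate. This ring is factorial and free over $\Z[v^{\pm1}]$.

We identify weights and coweights of $G$ with one lattice $\Lambda$ by means of the standard form $\langle\cdot,\cdot\rangle$ with orthonormal basis $\epsilon_i$. For a factor $GL_n$ put $\omega_k=\epsilon_1+\dots+\epsilon_k$ for $0\le k\le n$, and $\alpha_k=\epsilon_k-\epsilon_{k+1}$ for $1\le k<n$. The label of the factor is suppressed: an index $k$ carries its factor with it, and $k\pm1$ and $n$ refer to the same factor. We write $\lambda'\le\lambda$ if $\lambda-\lambda'$ is a sum of simple roots. The Weyl group is denoted $W$, and $W_\lambda$ is the stabilizer of $\lambda$.

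Let $R=\bigoplus_{\xi\in\Lambda}\kk x^\xi$ be the group ring of $\Lambda$. Let $S\subset R$ be the multiplicative set generated by $1-q^jx^\alpha$ for all $j\in\Z$ and all roots $\alpha$, and let $R_S$ be the localization. The algebra $\D$ of difference operators consists of finite sums $f=\sum f_\lambda D^\lambda$ with $f_\lambda\in R_S$, where
\[
D^\lambda x^\xi=q^{\langle\xi,\lambda\rangle}x^\xi D^\lambda .
\]
Its completion $\widehat\D$ consists of the series supported on finite unions of cones $\{\lambda'\le\lambda\}$. The notation $f=aD^\lambda+\cdots$ means that all other exponents in $f$ are less than $\lambda$. Such an $f$ is invertible in $\widehat\D$ whenever $a$ is invertible in $R_S$.

Every weight space $N_\nu$ is a representation of $F$. Its characteristic polynomial
\[
P_\nu(y)=\sum_r(-1)^r[{\textstyle\bigwedge^r}N_\nu]\,y^r
\]
is a string, and $P_{w\nu}=P_\nu$ for $w\in W$. Define
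\[
E_\lambda=\prod_{\langle\nu,\lambda\rangle<0}P_\nu^{[-\langle\nu,\lambda\rangle]}(x^\nu),\qquad
u_\lambda=\prod_{\alpha>0}\ \prod_{j=0}^{\langle\alpha,\lambda\rangle-1}(1-q^{-j}x^{-\alpha})^{-1},
\]
where $\nu$ runs over the weights of $N$, and $u_\lambda$ is defined for dominant $\lambda$ only. Both expressions are $W_\lambda$-invariant.

The algebra $\A(G,N)$ is the convolution algebra $K^{(G(\O)\times F)\rtimes\C^\times}(\mathcal R)$, where $\O$ is the ring of formal power series and $\mathcal R$ is the space of triples over the affine Grassmannian of $G$. As in \cite{BFN}, loop rotation acts on $N$ with an additional weight $1/2$. We only use the following standard description; see \cite[Sections 5 and 6]{BFN}, and \cite[Section 8]{FT} for the $K$-theoretic setting.

\begin{proposition}\label{bfn}
Localization to fixed points gives embeddings of $\kk$-algebras $\A(G,N)\subseteq\A(G,0)\subset\D^W$ with the following properties.

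{\rm (a)} If $f\in\A(G,N)$, then $f_\lambda\in E_\lambda R_S$ for all $\lambda$.

{\rm (b)} For any dominant $\lambda$ and any $g\in R^{W_\lambda}$, the algebra $\A(G,N)$ contains an element $gE_\lambda u_\lambda D^\lambda+\cdots$.

{\rm (c)} If $\lambda$ is maximal in the support of $f\in\A(G,N)$, then $\lambda$ is dominant and $f_\lambda\in R^{W_\lambda}E_\lambda u_\lambda$.
\end{proposition}

Properties (b) and (c) come from the filtration by $G(\O)$-orbits. In (a) it matters that only $S$ is inverted, so we recall the reason. Over an Iwahori cell with its fixed point removed, $\mathcal R$ is a vector bundle, and its torus-equivariant $K$-group is annihilated by the Euler class of the cell. Up to a unit, this class lies in $S$. Hence, after $S$ is inverted, every class is a combination of the classes of the fibers over fixed points. The fiber over $\lambda$ is sent to $E_\lambda D^\lambda$, again up to a unit.

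We repeatedly use the following \emph{descending induction}. For $f\in\widehat\D$, the set of dominant coweights lying weakly below some element of the support of $f$ is finite. If $\lambda$ is dominant and maximal in the support, then subtracting any element $f_\lambda D^\lambda+\cdots$ from $f$ makes this set strictly smaller.

For a factor $GL_n$ and a symmetric Laurent polynomial $g$ in $k$ variables, put
\[
M_k[g]=\sum_{|I|=k}g(x_I)\prod_{i\in I,\,j\notin I}\frac{x_i}{x_i-x_j}\ \prod_{i\in I}D^{\epsilon_i},
\qquad M_{k,m}=M_k[(x_1\cdots x_k)^m],
\]
and $M_{0,m}=1$. Since $\omega_k$ is minuscule, $M_k[g]\in\A(G,0)$ by Proposition~\ref{bfn}(b). At $q=1$ one has $M_{1,m}=wA^mu$, where $A=\operatorname{diag}(x_1,\dots,x_n)$, $u$ is a column of ones and $w$ is the row of the summands of $M_{1,0}$. Formula \eqref{raising} below then gives $M_{k,m}=\det(wA^{m+s-r}u)_{r,s=1}^k$, the determinant of a product of two Krylov matrices. We therefore call $M_{k,m}$ \emph{quantum Krylov minors}.

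By \cite{DK1,DK2}, these operators satisfy the quantum $Q$-system. Namely, $M_{k,m}$ and $M_{l,m}$ commute, and
\begin{equation}\label{qsystem}
\begin{aligned}
M_{k,m}M_{l,m+1}&=q^{\langle\omega_k,\omega_l\rangle}M_{l,m+1}M_{k,m},\\
q^kM_{k,m+1}M_{k,m-1}&=M_{k,m}^2-M_{k+1,m}M_{k-1,m}\qquad(1\le k<n).
\end{aligned}
\end{equation}
We normalize them as $\Delta_{k,m}=(-v)^{-k(k-1)/2}v^{km}M_{k,m}$.

Let $L=\Lambda\oplus\Lambda$ with the form
\[
((\xi,\lambda),(\xi',\lambda'))=\langle\xi',\lambda\rangle-\langle\xi,\lambda'\rangle .
\]
The vectors $(m\omega_k,\omega_k)$ with $1\le k\le n$ and $m=0,1$ form a basis of $L$. By \eqref{qsystem}, the assignment $X^{(m\omega_k,\omega_k)}\mapsto\Delta_{k,m}$ for $m=0,1$ defines a homomorphism $\T\to\widehat\D$. Under this homomorphism,
\begin{equation}\label{leading}
X^{(\omega_k,0)}=M_{k,1}M_{k,0}^{-1},\qquad X^{(\xi,0)}=x^\xi+\cdots,\qquad X^{(0,\lambda)}=U_\lambda D^\lambda+\cdots .
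\end{equation}
Here $U_\lambda$ is invertible in $R_S$, and for dominant $\lambda$ it equals $u_\lambda$ up to a sign and a power of $v$.

For $g\in R$, let $g(X)$ be the result of substituting $X^{(\xi,0)}$ for $x^\xi$. Every $f\in\T$ has a unique expansion
\begin{equation}\label{expansion}
f=\sum_\lambda g_\lambda(X)X^{(0,\lambda)},\qquad g_\lambda\in R.
\end{equation}
If $\lambda$ is maximal with $g_\lambda\ne0$, then $\lambda$ is maximal in the support of the image of $f$, and $f_\lambda=g_\lambda U_\lambda$. In particular, the homomorphism is injective, and we regard $\T$ as a subring of $\widehat\D$.

The seed $\Sigma_{G,N}$ has the torus $\T$ and two kinds of vertices. Each simple root $\alpha_k$ gives two \emph{gauge vertices} $k^+$ and $k^-$ with
\[
\gamma_{k^+}=(\alpha_k,\alpha_k),\qquad\gamma_{k^-}=(0,-\alpha_k),
\]
both with the string $1+y$. Each nonzero antidominant weight $\nu$ of $N$ gives a \emph{matter vertex} with the vector $\gamma_\nu=(\nu,0)$ and the string $P_\nu$. Thus the quiver has two edges $k^+\to k^-$, one edge $l^-\to k^+$ for $l=k\pm1$, and $-\langle\nu,\alpha_k\rangle$ copies of each of the edges $k^-\to\nu$ and $\nu\to k^+$.

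\begin{theorem}\label{main}
For any $G$, $F$ and $N$ as above, $\A(G,N)=\UU(\Sigma_{G,N})$ as subrings of $\widehat\D$.
\end{theorem}

\begin{proof}
By Proposition~\ref{bound}, it suffices to compute the upper bound. The gauge vertices are handled by the following statement.

\begin{lemma}\label{pure}
$\U(\Sigma_{G,0})=\A(G,0)$.
\end{lemma}

For an open ray $\rho\subset\Lambda\otimes\mathbb R$, let $E_{\rho,\lambda}$ be the product of those factors of $E_\lambda$ for which $\nu\in\rho$. Then $E_\lambda=\prod_\rho E_{\rho,\lambda}$ and $w(E_{\rho,\lambda})=E_{w\rho,w\lambda}$.

\begin{lemma}\label{coprime}
For a fixed $\lambda$, the polynomials $E_{\rho,\lambda}$ are pairwise coprime in $R$, and they are coprime to all elements of $S$.
\end{lemma}

We identify $\rho$ with the ray $(\rho,0)$ in $L\otimes\mathbb R$. The main step is the following.

\begin{lemma}\label{matter}
Let $\rho$ contain an antidominant weight of $N$, and let $f\in\T$. Then $f\in\T_\rho$ if and only if $f_\lambda\in E_{\rho,\lambda}R_S$ for all $\lambda\in\Lambda$.
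\end{lemma}

Lemma~\ref{pure} is proved in Section~\ref{pureproof}, and Lemmas~\ref{coprime} and~\ref{matter} in Section~\ref{matterproof}.

No ray contains both a gauge vector and a matter vector. By Lemmas~\ref{pure} and~\ref{matter}, $\U(\Sigma_{G,N})$ therefore consists of those $f\in\A(G,0)$ for which $f_\lambda\in E_{\rho,\lambda}R_S$ for all $\lambda$ and all antidominant $\rho$. Such an $f$ is $W$-invariant, so the same condition holds for all $\rho$. By Lemma~\ref{coprime},
\begin{equation}\label{description}
\U(\Sigma_{G,N})=\{f\in\A(G,0):\ f_\lambda\in E_\lambda R_S\ \text{for all }\lambda\}.
\end{equation}

The right hand side contains $\A(G,N)$ by Proposition~\ref{bfn}(a). Conversely, let $f\ne0$ belong to it, and let $\lambda$ be maximal in the support of $f$. By Proposition~\ref{bfn}(c) for the zero representation, $\lambda$ is dominant and $f_\lambda=gu_\lambda$ with $g\in R^{W_\lambda}$. By Lemma~\ref{coprime}, $E_\lambda$ divides $g$ in $R$, and the quotient is $W_\lambda$-invariant. Proposition~\ref{bfn}(b) now provides an element $f_\lambda D^\lambda+\cdots$ of $\A(G,N)$. We subtract it from $f$ and conclude by descending induction.
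\end{proof}

\section{Example 1: Quivers with loops and the spherical double affine Hecke algebra}\label{loops}

Suppose that $F$ is a torus. Then every $P_\nu$ is a product of linear strings. Replace the vertex $\nu$ by $\dim N_\nu$ vertices with the same vector $\gamma_\nu$ and with these linear strings. This does not change the upper bound, so by Proposition~\ref{bound} it does not change the ring of universally Laurent elements.

Let now $\Gamma$ be any quiver, with loops and multiple edges allowed, and put
\[
G=\prod_aGL_{n_a},\qquad N=\bigoplus_{a\to b}\Hom(\C^{n_a},\C^{n_b})\oplus\bigoplus_a(\C^{n_a})^{\oplus w_a}.
\]
Loops at vertices with $n_a=1$ contribute only the zero weight, and we omit them. Let $F$ be the torus that rescales each edge summand and each copy of $\C^{n_a}$ separately. Each of these summands has exactly one nonzero antidominant weight, and its multiplicity is one. This weight is $\epsilon_{b,n_b}-\epsilon_{a,1}$ for an edge $a\to b$, and $\epsilon_{a,n_a}$ for a copy of $\C^{n_a}$.

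Write the resulting linear strings as $1+z_iy$. The elements $z_iX^{\gamma_i}$, together with $X^{(\epsilon_{a,1},0)}$ and $X^{(0,\epsilon_{a,1})}$ for all $a$, freely generate $\T$ as a quantum torus over $\Z[v^{\pm1}]$. Taking the latter elements as frozen variables, we obtain the following.

\begin{corollary}\label{quivers}
The Coulomb branch algebra of any quiver gauge theory is the ring of universally Laurent elements of an ordinary quantum cluster Poisson structure. Its seed has $2(n_a-1)+w_a$ mutable and two frozen vertices for each vertex $a$ of $\Gamma$, and one mutable vertex for each edge.
\end{corollary}

For one vertex with one loop we have $N=\mathfrak{gl}_n$ with $n\ge2$, and $F=\C^\times$ with character $z$. The only matter vertex is $\nu=\epsilon_n-\epsilon_1$, and it is attached by the paths $1^-\to\nu\to1^+$ and $(n-1)^-\to\nu\to(n-1)^+$. For $n=2$ this gives the Markov quiver, in agreement with \cite{DKSS}. Put $t=v^{-1}z$.

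\begin{corollary}\label{daha}
Over $\Q(v,t)$, the spherical double affine Hecke algebra of $GL_n$ coincides with $\UU(\Sigma_{GL_n,\mathfrak{gl}_n})$. It is thus the ring of universally Laurent elements of an ordinary seed with $2n-1$ mutable vertices.
\end{corollary}

\begin{proof}
By Proposition~\ref{bfn}(b), $\A(G,N)$ contains the operators
\[
\M_k[g]=\sum_{|I|=k}g(x_I)\prod_{i\in I,\,j\notin I}\frac{x_i-tx_j}{x_i-x_j}\ \prod_{i\in I}D^{\epsilon_i}.
\]
For dominant $\lambda$, $\lambda'$, relation \eqref{cocycle} gives $E_\lambda D^\lambda E_{\lambda'}D^{\lambda'}=E_{\lambda+\lambda'}D^{\lambda+\lambda'}$. Hence the argument of Step~1 in Section~\ref{pureproof} shows that these operators and $\M_n[1]^{-1}$ generate $\A(G,N)$. For the power sums $\mathsf p_r$, $r\ne0$, one has
\[
[\mathsf p_r(x),\M_k[g]]=(1-q^r)\M_k[\mathsf p_rg].
\]
So over $\Q(v,t)$ the algebra is generated by symmetric Laurent polynomials, the Macdonald operators $\M_k[1]$, and $\M_n[1]^{-1}$. These elements generate the spherical double affine Hecke algebra in its faithful polynomial representation, see \cite{SV}. It remains to note that upper bounds commute with localization of $\kk$, and to apply Proposition~\ref{bound} over $\Q(v,t)$.
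\end{proof}

\section{Example 2: A nonabelian flavor group}\label{flavor}

Let $G=GL_n\times GL_1$ and $F=GL_d$. Fix $1\le j<n$ and take $N=\bigwedge^j(\C^n)^*\otimes\C^d$, with $GL_1$ acting by scalars. Denote the weight of $GL_1$ by $\epsilon_0$, and put $x_0=x^{\epsilon_0}$. There is one matter vertex $\nu=\epsilon_0-\omega_j$, of multiplicity $d$. Its string $\sum c_ry^r$ is the characteristic polynomial of $F$ on $\C^d$.

Put $\varphi=D^{\epsilon_0}$ and $\varphi_{k,m}=\varphi^{\min(j,k)}\Delta_{k,m}$. In the grading of the matter vertex, $\varphi$ has degree $-1$, while $x_0$, $\varphi_{k,0}$ and $\varphi_{k,1}$ have degree $0$. By Lemma~\ref{pure} and Theorem~\ref{main}, all of these elements lie in $\A(G,N)$.

The vector $\tau=d(\omega_j,\omega_j)+(dj-1)(0,\epsilon_0)$ has degree $1$. Hence
\[
\varphi^*=\theta_\nu(X^\tau)=\sum_{r=0}^dc_rX^{\tau+r\gamma_\nu}
\]
satisfies the condition of the matter vertex. Up to a power of $v$, the $r$th monomial here equals $x_0^r\Delta_{j,0}^r\Delta_{j,1}^{d-r}\varphi^{dj-1}$, which lies in $\A(G,0)$. Therefore $\varphi^*\in\A(G,N)$, and for some integers $a_r$,
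\[
\varphi\varphi^*=\sum_{r=0}^dv^{a_r}c_r\,(x_0\varphi_{j,0})^r\varphi_{j,1}^{d-r}.
\]
This relation has the same form as the generalized exchange relation for the core determinant in \cite[Theorem 3.2]{GSV2}.

\section{Example 3: The symmetric square}\label{sym}

Let $G=GL_n$ with $n\ge2$, let $F$ be trivial, and let $N=S^2\C^n$. Although $N$ is irreducible, the seed has two matter vertices, $2\epsilon_n$ and $\epsilon_{n-1}+\epsilon_n$.

The vertex of the lowest weight $2\epsilon_n$ alone does not suffice. Indeed, the coweight $\lambda=-\epsilon_n$ is dominant and minuscule. By Proposition~\ref{bfn}(b), $\A(G,0)$ contains an element $f$ supported on $\{-\epsilon_1,\dots,-\epsilon_n\}$ with
\[
f_\lambda=(1-v^{-1}x_n^2)(1-v^{-3}x_n^2)u_\lambda .
\]
By Lemmas~\ref{pure} and~\ref{matter} and Proposition~\ref{bound}, $f$ is universally Laurent for the seed with the vertex $\epsilon_{n-1}+\epsilon_n$ removed. However, $f_\lambda$ is not divisible by $1-v^{-1}x_{n-1}x_n$, and so $f\notin\A(G,N)$.

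\section{Properties of upper bounds and Krylov minors}\label{proofs}

\subsection{Invariance of the upper bound}\label{boundproof}

Let $B=\bigoplus_{m\in\Z}B_m$ be a graded ring with an invertible element $\eta\in B_1$, and let $h$ be central in $B_0$. Denote by $\widehat B$ the ring of formal sums whose degrees are bounded from above. Put $h_s=\eta^sh\eta^{-s}$; these elements are also central in $B_0$. Put $H_m=h_0\cdots h_{m-1}$ for $m>0$ and $H_m=1$ for $m\le0$.

Let $\widehat B\langle h\rangle$ be the set of sums whose component of degree $m$ lies in $H_mB_m$ for all $m$, and let $B\langle h\rangle=B\cap\widehat B\langle h\rangle$. By \eqref{cocycle}, $\T_\rho=\T\langle H_{\rho,1}\rangle$ for the grading $\deg_\rho$. The next lemma shows that this condition depends only on leading terms.

\begin{lemma}\label{transfer}
The set $\widehat B\langle h\rangle$ is a ring. Let $(B',h')$ be another pair as above, and let $\iota\colon B\to\widehat B'$ be a ring homomorphism such that $\iota(B_m)\subseteq\widehat B'_{\le m}$ for all $m$ and $\iota(h)\in h'+\widehat B'_{\le-1}$. Then $\iota(B\langle h\rangle)\subseteq\widehat B'\langle h'\rangle$.
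\end{lemma}

\begin{proof}
We have $H_mB_m\cdot H_{m'}B_{m'}=H_m(\eta^mH_{m'}\eta^{-m})B_{m+m'}$. Each of $h_0,\dots,h_{m+m'-1}$ occurs as a factor in $H_m(\eta^mH_{m'}\eta^{-m})$, which proves the first claim.

Since $H_mB_m=(h\eta)^mB_0$ for $m>0$, the ring $B\langle h\rangle$ is generated by $B_{\le0}$ and $h\eta$. Now $\iota(B_{\le0})\subseteq\widehat B'_{\le0}$ and $\iota(h\eta)\in h'B'_1+\widehat B'_{\le0}$, and both of these sets lie in $\widehat B'\langle h'\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bound}]
The automorphisms $\theta_i$ with $\gamma_i\in\rho$ commute; let $\theta_\rho$ be their product. Mutating at all these vertices in turn gives a seed with the torus $\theta_\rho(\T)$. The map $\theta_\rho^{-1}$ multiplies the component of degree $m$ on the left by $H_{\rho,m}^{-1}$, and for $m\le0$ this factor is a polynomial. Hence $\T\cap\theta_\rho(\T)=\T_\rho$, and so $\UU(\Sigma)\subseteq\U(\Sigma)$.

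For the opposite inclusion, it suffices to show that $\U(\Sigma)\subseteq\U(\Sigma')$ for the seed $\Sigma'$ adjacent in direction $k$. Let $f\in\U(\Sigma)$, $g=\theta_k^{-1}(f)$ and $y=X^{\gamma_k}$. We must check that $g$ lies in $\T$ and satisfies the conditions defined by the data \eqref{mutation}.

Consider first the two rays on the line $\mathbb R\gamma_k$. The data of the vertices other than $k$ on this line do not change. Decompose $f$ and $g$ according to the value $l$ of $(\gamma_k,\cdot)$, so that $g_l=P_k^{[l]}(y)^{-1}f_l$. For $l>0$ this removes exactly the factor contributed by the vertex $k$. For $l<0$ it multiplies $f_l$ by $\prod_{s=1}^{-l}P_k(v^{2s-1}y)$, which equals $(P_k')^{[-l]}(y^{-1})$ up to an invertible monomial. Thus $g\in\T$, and the conditions for both rays hold.

The map $\gamma\mapsto\gamma+d_k\max(0,(\gamma,\gamma_k))\gamma_k$ is a positively homogeneous bijection that fixes this line. It therefore matches each remaining ray $\rho$ of $\Sigma$ with a ray $\rho'$ of $\Sigma'$ that carries the same vertices. Let $\gamma_j\in\rho$. There are three cases.

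\emph{Case 1: $(\gamma_j,\gamma_k)<0$.} The data on $\rho$ do not change, and $y$ has negative degree. Expanding in powers of $y$ turns $\theta_k^{-1}$ into a homomorphism $\iota\colon\T\to\widehat\T$ such that $\iota(X^\gamma)-X^\gamma$ has lower degree than $X^\gamma$. By Lemma~\ref{transfer}, $g=\iota(f)$ satisfies the condition for $\rho'=\rho$.

\emph{Case 2: $(\gamma_j,\gamma_k)>0$.} Let $\ell(\gamma)=\gamma+d_k(\gamma,\gamma_k)\gamma_k$. This is an isometry of $L$ that fixes $\gamma_k$ and sends $\gamma_j$ to $\gamma_j'$. Thus $\deg_{\rho'}\circ\,\ell=\deg_\rho$, and $y^{-1}$ has negative degree for $\rho'$. Expanding $\theta_k^{-1}$ in powers of $y^{-1}$ gives
\[
\iota(X^\gamma)=p^{(\gamma,\gamma_k)}X^{\ell(\gamma)}+\text{terms of lower degree}.
\]
By \eqref{mutation}, the top component of $\iota(H_{\rho,1})$ is the element $H_{\rho',1}$ of the new seed. So Lemma~\ref{transfer} applies again.

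\emph{Case 3: $(\gamma_j,\gamma_k)=0$.} The data on $\rho$ do not change, and $y$ commutes with $H_{\rho,m}$. Decompose $f$ with respect to both gradings. A component $f'$ of degrees $m>0$ and $l$ lies in $H_{\rho,m}\T$, and the corresponding component of $g$ is $P_k^{[l]}(y)^{-1}f'$. For $l\le0$ it clearly lies in $H_{\rho,m}\T$.

For $l>0$ it suffices to know that $P_k^{[l]}(y)$ acts injectively on $\T/H_{\rho,m}\T$. Let $\delta$ be the primitive vector on $\rho$; it is linearly independent of $\gamma_k$. Then $\T$ is a free left module over the Laurent polynomial ring $\kk[X^{\pm\delta},y^{\pm1}]$. In this ring, $P_k^{[l]}(y)$ is not a zero divisor modulo $H_{\rho,m}\in\kk[X^\delta]$, since it is a polynomial in $y$ with constant term~$1$.
\end{proof}

\subsection{The pure gauge theory}\label{pureproof}

\begin{proof}[Proof of Lemma~\ref{pure}]
Write $\U=\U(\Sigma_{G,0})$.

\emph{Step 1: $\A(G,0)$ is generated by the operators $M_{1,m}$, $m\in\Z$, and $M_{n,0}^{-1}$, taken for all factors.} It suffices to describe the argument for one factor. Let $\lambda=\sum c_k\omega_k$ be dominant, and let $K=\{k<n:c_k>0\}\cup\{n\}$. Consider the product of the operators $M_k[g_k]M_{k,0}^{c_k-1}$ over $k\in K$, with $k$ decreasing from left to right. It has the form
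\[
u_\lambda\prod_{k\in K}\tilde g_k(x_1,\dots,x_k)D^\lambda+\cdots,
\]
where $\tilde g_k$ is obtained from $g_k$ by multiplying all its arguments by the same power of $q$.

The products $\prod\tilde g_k$ span $R^{W_\lambda}$. Indeed, the elementary symmetric functions of $x_{k'+1},\dots,x_k$ are polynomials in those of $x_1,\dots,x_k$ and those of $x_1,\dots,x_{k'}$. By Proposition~\ref{bfn}(c) and descending induction, the operators $M_k[g]$ and $M_{n,0}^{-1}$ generate $\A(G,0)$.

Let $\Phi$ be the linear map that sends $y_1^{m_1}\cdots y_k^{m_k}$ to $M_{1,m_1}\cdots M_{1,m_k}$. For a weakly decreasing $\mathbf m\in\Z^k$, let $s_{\mathbf m}$ be the Schur Laurent polynomial. Then (cf.\ \cite{DK2})
\begin{equation}\label{raising}
M_k[s_{\mathbf m}]=\Phi\Big(y^{\mathbf m}\prod_{r<s}(1-qy_r/y_s)\Big).
\end{equation}
To see this, expand the right hand side as a sum over sequences $(i_1,\dots,i_k)$. In each term, $y_r$ is evaluated at $x_{i_r}$ shifted by the preceding difference operators. If an index is repeated, then $y_s=qy_r$ for its first two occurrences $r<s$, and the term vanishes. If the indices are distinct, the product in \eqref{raising} cancels all shifted denominators. Summation over the orderings of $I=\{i_1,\dots,i_k\}$ then gives the Weyl character formula for $s_{\mathbf m}(x_I)$. Since Schur polynomials span all symmetric Laurent polynomials, Step~1 is complete.

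\emph{Step 2: $\A(G,0)\subseteq\U$.} The form $(\gamma_{k^+},\cdot)$ equals $-1$ on $(0,\omega_k)$ and vanishes on the other basis vectors of $L$. The same holds for $(\gamma_{k^-},\cdot)$ and $(\omega_k,\omega_k)$. So the vectors $-\gamma_{k^\pm}$ are the columns of an exchange matrix compatible with the form. We get a quantum seed in the sense of \cite{BZ}, with mutable variables $\Delta_{k,0},\Delta_{k,1}$ for $k<n$ and frozen variables $\Delta_{n,0},\Delta_{n,1}$. Its adjacent tori are $\theta_{k^\pm}(\T)$, so its upper bound is $\U$. The extension of scalars from $\Z[v^{\pm1}]$ to $\kk$ is harmless here, since $\kk$ is free.

Relations \eqref{qsystem} give
\begin{equation}\label{adjacent}
\begin{aligned}
\Delta_{k,2}&=X^{(2\omega_k,\omega_k)}+X^{(2\omega_k,\omega_k)-\gamma_{k^+}},\\
\Delta_{k,-1}&=X^{(-\omega_k,\omega_k)}+X^{(-\omega_k,\omega_k)+\gamma_{k^-}},
\end{aligned}
\end{equation}
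and these are the exchange relations of this seed. Mutation at all $k^+$ gives a seed of the same form built on $\Delta_{k,1},\Delta_{k,2}$, and mutation at all $k^-$ gives one built on $\Delta_{k,-1},\Delta_{k,0}$. This is the cluster realization of the $Q$-system \cite{Ke,DK2}.

Hence every $\Delta_{k,m}$ with $k<n$ is a quantum cluster variable, and it lies in $\U$ by the quantum Laurent phenomenon \cite[Section 5]{BZ}. The elements $\Delta_{n,m}^{\pm1}$ are Laurent monomials in the frozen variables. The claim now follows from Step~1.

\emph{Step 3: $\U\subseteq\A(G,0)$.} Let $0\ne f\in\U$, and let $\lambda$ be maximal with $g_\lambda\ne0$ in \eqref{expansion}. We show that $\lambda$ is dominant and $g_\lambda\in R^{W_\lambda}$.

Fix a simple root $\alpha_k$ with reflection $s_k$, and freeze all vertices except $k^\pm$. The resulting quantum seed is acyclic. By \cite[Section 7]{BZ}, the upper bound of an acyclic quantum seed is generated by its cluster variables, their neighbors, and the frozen variables with their inverses. Thus $f$ is a polynomial in
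\begin{equation}\label{generators}
\Delta_{k,m}\quad(-1\le m\le2),\qquad \Delta_{l,0}^{\pm1},\ \Delta_{l,1}^{\pm1}\quad(l\ne k).
\end{equation}
Grade $\T$ by the class of the second coordinate in $\Lambda/\Z\alpha_k$. By \eqref{adjacent}, the generators \eqref{generators} are homogeneous. So the component $f'$ of $f$ in the class of $\lambda$ is a linear combination of words in these generators, each of total class $\lambda$.

For such a word or generator, with leading exponent $\mu$, call the part of its expansion in $\widehat\D$ supported on $\mu+\Z\alpha_k$ its \emph{edge part}. The ray of $\alpha_k$ is a face of the cone spanned by the simple roots. Hence the edge part of a word is the product of the edge parts of its letters. For $l\ne k$, the edge part of $\Delta_{l,m}^{\pm1}$ is a single $s_k$-invariant term. The edge part of $\Delta_{k,m}$ consists of two terms interchanged by $s_k$.

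Consequently, the part of $f'$ supported on $\lambda+\Z\alpha_k$ is a finite $s_k$-invariant sum. By the maximality of $\lambda$, it is supported on $\lambda-\Z_{\ge0}\alpha_k$, and its coefficient at $D^\lambda$ is $g_\lambda U_\lambda\ne0$. So $s_k\lambda$ lies in its support, which gives $\langle\alpha_k,\lambda\rangle\ge0$. If equality holds, then $g_\lambda U_\lambda$ is $s_k$-invariant.

Since $k$ is arbitrary, $\lambda$ is dominant and $g_\lambda U_\lambda$ is $W_\lambda$-invariant. As $U_\lambda$ is then proportional to $u_\lambda$, we get $g_\lambda\in R^{W_\lambda}$. By Proposition~\ref{bfn}(b), $\A(G,0)$ contains an element $f_\lambda D^\lambda+\cdots$, and this element lies in $\U$ by Step~2. Descending induction completes the proof.
\end{proof}

\subsection{Matter vertices}\label{matterproof}

\begin{proof}[Proof of Lemma~\ref{coprime}]
Two distinct rays that contribute to $E_\lambda$ are not opposite, because $\lambda$ is negative on both. So the corresponding $E_{\rho,\lambda}$ are polynomials with constant term $1$ in two independent monomials. They are coprime by the argument of Case~3 in Section~\ref{boundproof}.

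Every root $\alpha$ is primitive in $\Lambda$, so $1-q^jx^\alpha$ is prime in $R$. It remains to check that $P_\nu(v^{1-2s}x^\nu)$ does not vanish under the substitution $x^\alpha=q^{-j}$. If $\nu\notin\Z\alpha$, the result is a polynomial with constant term $1$ in a nontrivial monomial. If $\nu\in\Z\alpha$, the result is the value of $P_\nu$ at an odd power of $v$. This value is nonzero, since the coefficients of $P_\nu$ do not involve $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{matter}]
Let $\nu_0$ be the primitive vector on $\rho$. Then $\deg_\rho(\xi,\lambda)=-\langle\nu_0,\lambda\rangle$. In terms of the expansion \eqref{expansion}, $f\in\T_\rho$ means that $E_{\rho,\lambda}$ divides $g_\lambda$ in $R$ for all $\lambda$.

Assign the same degree $-\langle\nu_0,\lambda\rangle$ to $R_SD^\lambda$. Since $\nu_0$ is antidominant, simple roots have nonnegative degree, and so degrees are bounded from above on the support of any element of $\widehat\D$. Let $B'_m$ be the set of homogeneous elements of $\widehat\D$ of degree $m$, and let $B'=\bigoplus B'_m$. Then $\widehat\D$ is a subring of $\widehat B'$, and by \eqref{leading} the embedding $\T\subset\widehat\D$ does not increase degrees.

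Let $\nu=\sum c_k\omega_k$ be a weight of $N$ on $\rho$, so that $c_k=\langle\nu,\alpha_k\rangle\le0$ for $k<n$. If $k<n$ and $c_k\ne0$, then $\alpha_k$ has positive degree. All exponents in $M_{k,m}$ other than $\omega_k$ are at most $\omega_k-\alpha_k$, so the top component of $M_{k,m}$ is the single term $x^{m\omega_k}u_{\omega_k}D^{\omega_k}$. For $k=n$ this is the whole operator. Therefore,
\begin{equation}\label{ratio}
X^{(\nu,0)}=\prod_k\big(M_{k,1}M_{k,0}^{-1}\big)^{c_k}=x^\nu+\text{terms of negative degree}.
\end{equation}

Let $h'$ be obtained from $H_{\rho,1}$ by replacing each $X^{(\nu,0)}$ with $x^\nu$. This element is central in $B'_0$. By \eqref{cocycle}, an element of $\widehat\D$ lies in $\widehat B'\langle h'\rangle$ exactly when its coefficient at $D^\lambda$ lies in $E_{\rho,\lambda}R_S$ for all $\lambda$. By \eqref{ratio}, $H_{\rho,1}\in h'+\widehat B'_{\le-1}$. Lemma~\ref{transfer} now gives the ``only if'' part.

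For the converse, we use induction on the number of terms in \eqref{expansion}. Suppose that $f_\lambda\in E_{\rho,\lambda}R_S$ for all $\lambda$, and take $\lambda$ maximal with $g_\lambda\ne0$. Then $f_\lambda=g_\lambda U_\lambda$, so $E_{\rho,\lambda}$ divides $g_\lambda$ in $R$ by Lemma~\ref{coprime}. Hence $g_\lambda(X)X^{(0,\lambda)}\in\T_\rho$. By the part already proved, $f-g_\lambda(X)X^{(0,\lambda)}$ again satisfies the assumption, and it has fewer terms.
\end{proof}

\begin{thebibliography}{00}

\bibitem{ACC} M.~Alim, S.~Cecotti, C.~C\'ordova, S.~Espahbodi, A.~Rastogi, and C.~Vafa, \textit{$\mathcal N=2$ quantum field theories and their BPS quivers}, Adv. Theor. Math. Phys. \textbf{18} (2014), 27--127.

\bibitem{AG} F.~Ambrosino and D.~Gaiotto, \textit{Renormalization group flow in Schur quantization}, preprint, 2025.

\bibitem{BZ} A.~Berenstein and A.~Zelevinsky, \textit{Quantum cluster algebras}, Adv. Math. \textbf{195} (2005), 405--455.

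\bibitem{BFN} A.~Braverman, M.~Finkelberg, and H.~Nakajima, \textit{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018), 1071--1147.

\bibitem{CW1} S.~Cautis and H.~Williams, \textit{Cluster theory of the coherent Satake category}, J. Amer. Math. Soc. \textbf{32} (2019), 709--778.

\bibitem{CW2} S.~Cautis and H.~Williams, \textit{Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories}, arXiv:2306.03023.

\bibitem{CS} L.~Chekhov and M.~Shapiro, \textit{Teichm\"uller spaces of Riemann surfaces with orbifold points of arbitrary order and cluster variables}, IMRN (2014), no.~10, 2746--2772.

\bibitem{DK1} P.~Di Francesco and R.~Kedem, \textit{Difference equations for graded characters from quantum cluster algebra}, Transform.~Groups \textbf{23} (2018), 391--424.

\bibitem{DK2} P.~Di Francesco and R.~Kedem, \textit{Quantum $Q$ systems: from cluster algebras to quantum current algebras}, Lett. Math. Phys. \textbf{107} (2017), 301--341.

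\bibitem{DKSS} P.~Di Francesco, R.~Kedem, S.~Khoroshkin, G.~Schrader, and A.~Shapiro, \textit{Ruijsenaars wavefunctions as modular group matrix coefficients}, Lett. Math. Phys. \textbf{114} (2024).

\bibitem{FT} M.~Finkelberg and A.~Tsymbaliuk, \textit{Multiplicative slices, relativistic Toda and shifted quantum affine algebras}, Progr. Math. \textbf{330} (2019), 133--304.

\bibitem{FG} V.~Fock and A.~Goncharov, \textit{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 865--930.

\bibitem{FZ} S.~Fomin and A.~Zelevinsky, \textit{Cluster algebras I: Foundations}, J. Amer. Math. Soc. \textbf{15} (2002), 497--529.

\bibitem{GMN} D.~Gaiotto, G.~Moore, and A.~Neitzke, \textit{Framed BPS states}, Adv. Theor. Math. Phys. \textbf{17} (2013), 241--397.

\bibitem{GSV1} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \textit{Drinfeld double of $GL_n$ and generalized cluster structures}, Proc. Lond. Math. Soc. \textbf{116} (2018), 429--484.

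\bibitem{GSV2} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \textit{Periodic staircase matrices and generalized cluster structures}, arXiv:1912.00453.

\bibitem{GHK} M.~Gross, P.~Hacking, and S.~Keel, \textit{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.

\bibitem{Ke} R.~Kedem, \textit{$Q$-systems as cluster algebras}, J. Phys. A \textbf{41} (2008), 194011.

\bibitem{Na} T.~Nakanishi, \textit{Quantum generalized cluster algebras and quantum dilogarithms of higher degrees}, Theoret. and Math. Phys. \textbf{185} (2015), 1759--1768.

\bibitem{SV} O.~Schiffmann and E.~Vasserot, \textit{The elliptic Hall algebra, Cherednik Hecke algebras and Macdonald polynomials}, Compos. Math. \textbf{147} (2011), 188--234.

\bibitem{SS} G.~Schrader and A.~Shapiro, \textit{$K$-theoretic Coulomb branches of quiver gauge theories and cluster varieties}, arXiv:1910.03186.

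\bibitem{Te} C.~Teleman, \textit{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. \textbf{23} (2021), 3497--3520.

\end{thebibliography}
\end{document}
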